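\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sd}{\mathsf d}
\newcommand{\sC}{\mathsf c}
\newcommand{\sD}{\mathsf D}
\newcommand{\sr}{\mathsf r}
\newcommand{\sm}{\mathsf m}
\newcommand{\sP}{\mathsf p}
\newcommand{\sS}{\mathsf s}
\newcommand{\bff}{\mathbf f}
\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
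\newcommand{\dm}{d_{\mathrm m}}
\newcommand{\ds}{d_{\mathrm s}}
\newcommand{\dCA}{\dim_{\mathrm{CA}}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Martingale dimensions and conformal dimensions\\ of metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the martingale dimension of a symmetric diffusion satisfying the elliptic Harnack inequality is at most the conformal Assouad dimension of its state space. This bound depends neither on the diffusion nor on the reference measure. It comes from an estimate for capacities of balls, which also yields the recent bound of Chen and Murugan by a uniform version of the spectral dimension.

We then show that the Assouad dimension cannot be replaced by the Hausdorff dimension. For every $n\ge2$ and $\beta>2$, we construct a compact geodesic space of finite length carrying a diffusion with martingale dimension $n$ and two-sided sub-Gaussian heat kernel estimates of walk dimension $\beta$. This disproves a conjecture of Murugan. The same examples show that Hino's inequality $\dm\le\ds$ fails in general when the spectral dimension $\ds$ is defined by the on-diagonal decay of the heat kernel or by the heat trace.
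\end{abstract}

\section{Introduction}
The martingale dimension $\dm$ of a symmetric diffusion counts the independent noises that drive it. On a space with no smooth structure it serves as the dimension of the tangent space. Its definition involves all martingale additive functionals at once, and a basic problem is to control it by quantities that can be read off from the space or from the heat kernel.

Kusuoka \cite{Ku89} found that $\dm=1$ on Sierpinski gaskets. Hino \cite{Hi08,Hi13} extended this to p.c.f.\ self-similar sets. He also proved the inequality $\dm\le\ds$ on Sierpinski carpets, where $\ds$ is the spectral dimension, and expected it to hold on more general spaces. In \cite{Hi25} he obtained $\dm=1$ without self-similarity, from an oscillation estimate for harmonic functions and a lower bound on the capacities of points. That paper leaves open how to relax the second condition and how to reach upper bounds larger than one.

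Under Gaussian heat kernel estimates, Murugan \cite{Mu24a} identified $\dm$ with Cheeger's analytic dimension and concluded that it is at most the Hausdorff dimension. He conjectured that the same inequality holds under sub-Gaussian estimates \cite[Section~3.2]{Mu24a}. In that setting, Eriksson-Bique and Murugan \cite{EM25} proved that $\dm$ is finite. Chen and Murugan \cite{CM26} then bounded it by a spectral dimension defined uniformly over locations and pairs of small scales. See \cite{EM26} for a survey.

The spectral dimension changes under a time change, and the Hausdorff dimension changes when the metric is deformed. The martingale dimension is unaffected by both operations, so one should look for a bound with the same invariance. We prove that the elliptic Harnack inequality alone implies
\[
\dm\le\dCA(K,\sd),
\]
where the right-hand side is the conformal Assouad dimension of the state space. Thus the quasisymmetry class of a space limits the number of noises of every such diffusion on it. For instance, all of them have $\dm=1$ when the conformal dimension is less than two.

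Our second result shows that a dimension of Assouad type is unavoidable. For every walk dimension $\beta>2$, we construct sub-Gaussian diffusions with arbitrarily large martingale dimension on geodesic spaces of finite length. Murugan's conjecture is therefore false for each $\beta>2$, although it is a theorem for $\beta=2$. These diffusions satisfy $\sup_xp_t(x,x)\le Ct^{-(2+\delta)/2}$ with $\delta>0$ as small as we like, and their heat trace is of order $t^{-1/\beta}$. Hence the uniform spectral dimension in \cite{CM26} cannot be replaced by either of the customary ones.

The proof of the upper bound starts from Hino's method \cite{Hi13,Hi25}. If $\dm\ge n$, then some small balls carry harmonic maps into $\R^n$ with an almost scalar energy matrix, and one studies the images of the energy measures. The use of metric balls, and of the Poincar\'e inequality for functions of these coordinates, follows \cite{CM26}. Those papers establish Sobolev regularity of a limiting density and then work at one well-chosen point. We need control on \emph{every} sub-ball. To obtain it, we pull back Newtonian potentials, as in the theory of harmonic morphisms \cite{Fu78}, and test them against the square of an equilibrium potential. The resulting uniform bound on the image measure forces capacities to decay at least as fast as in $\R^n$. A length--volume argument, of the kind familiar in the study of conformal dimension \cite{MT10,Ki20}, then gives the theorem.

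The counterexample combines two known constructions. One is a singular quasisymmetric deformation of the cube, in the manner of Tukia \cite{Tu89} and Romney \cite{Ro19}. The other is the thickening of a compact set by a Whitney graph, as in Eriksson-Bique \cite{EB19}. The point is that for $\beta>2$ the deformation can be made compatible with a geodesic metric and a doubling speed measure.

Section~\ref{sec:def} recalls the two notions of dimension. Section~\ref{sec:results} states the results and collects preliminary estimates. The upper bounds are proved in Section~\ref{sec:proof}. Applications are given in Section~\ref{sec:appl}, and the counterexample in Section~\ref{sec:curve}.

\subsection*{Notation}
\begin{itemize}
\item $B(x,r)$ is an open ball, $tB(x,r)=B(x,tr)$, and $V(x,r)=\mu(B(x,r))$.
\item $f_B$ is the $\mu$-mean of $f$ over $B$, and $\osc_Bf=\sup_Bf-\inf_Bf$.
\item $\mathcal L^n$ is the Lebesgue measure, and $|\lambda|$ is the total variation of a signed measure $\lambda$.
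\item $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. In Sections~\ref{sec:results} and~\ref{sec:proof}, unless stated otherwise, $C$ depends only on $n$ and the constants in Assumption~\ref{ass}.
\end{itemize}

\section{Martingale dimensions and conformal dimensions}\label{sec:def}
Let $(K,\sd)$ be a metric space with at least two points whose closed balls are compact, and let $\mu$ be a Radon measure with full support. Let $(\cE,\cF)$ be a strongly local regular Dirichlet form on $L^2(K,\mu)$ with generator $L$; see \cite{FOT11}. Functions in $\cF$ are represented by quasi-continuous versions. For an open set $U$, put
\[
\cF_U=\{f\in\cF\mid f=0\text{ q.e.\ on }K\setminus U\}.
\]
A function $h$ in the extended Dirichlet space is \emph{harmonic} on $U$ if $\cE(h,f)=0$ for all $f\in\cF_U$.

The energy measures $\nu_{f,g}$ and $\nu_f=\nu_{f,f}$ are normalized by $\nu_{f,g}(K)=2\cE(f,g)$. They obey the chain rule and the Cauchy--Schwarz inequality, and they charge no set of zero capacity. Moreover, $\nu_f$ vanishes on any Borel set on which $f$ is q.e.\ constant. We add constants to functions freely, since on a bounded set a constant agrees with an element of $\cF$. Let $\nu$ be a minimal energy-dominant measure, that is, a measure whose null sets are exactly the common null sets of all the $\nu_f$.

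\begin{definition}
The \emph{(AF-)martingale dimension} $\dm$ is the least cardinality of a family of martingale additive functionals of finite energy such that every other one is a sum of stochastic integrals with respect to this family.
\end{definition}

We use only the following description of $\dm$.

\begin{theorem}[{\cite[Proposition~2.10 and Theorem~3.4]{Hi10}}]\label{th:index}
Let $\mathcal D$ be a dense subspace of $\cF$ and let $n\ge1$. Then $\dm\ge n$ if and only if there are $f_1,\dots,f_n\in\mathcal D$ such that $(d\nu_{f_i,f_j}/d\nu)_{i,j=1}^n$ is invertible on a set of positive $\nu$-measure.
\end{theorem}

A time change by a smooth Radon measure of full quasi-support preserves the core $\cF\cap C_c(K)$ and the energy measures of its elements. Hence it preserves $\dm$.

\begin{definition}
The \emph{Assouad dimension} of a metric space is the infimum of the numbers $q$ with the following property: for some $C$ and all $R\ge s>0$, an $s$-separated subset of a ball of radius $R$ has at most $C(R/s)^q$ points. A metric $\theta$ on $K$ is \emph{quasisymmetric} to $\sd$ if, for some homeomorphism $\omega$ of $[0,\infty)$,
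\[
\sd(x,y)\le t\,\sd(x,z)\quad\Longrightarrow\quad\theta(x,y)\le\omega(t)\,\theta(x,z).
\]
The \emph{conformal Assouad dimension} $\dCA(K,\sd)$ is the infimum of the Assouad dimensions of all such metrics.
\end{definition}

Quasisymmetry is an equivalence relation and preserves finiteness of the Assouad dimension. For connected spaces, $\dCA$ is also known as the Ahlfors regular conformal dimension; see \cite{MT10}.

\section{Main results and preliminary arguments}\label{sec:results}
We say that the \emph{elliptic Harnack inequality} (EHI) holds if there are $C_0,A\ge2$ such that, for every ball $B$ and every $h$ that is harmonic and non-negative on $AB$,
\[
\operatorname*{ess\,sup}_Bh\le C_0\operatorname*{ess\,inf}_Bh .
\]

\begin{theorem}\label{th:main}
If {\rm(EHI)} holds, then $\dm\le\dCA(K,\sd)$.
\end{theorem}

The analytic part of the proof takes place in the following setting. A \emph{scale function} is a homeomorphism $\Psi$ of $[0,\infty)$ such that $(R/r)^{\beta_1}\lesssim\Psi(R)/\Psi(r)\lesssim(R/r)^{\beta_2}$ for $R\ge r>0$, with $1<\beta_1\le\beta_2$. For $B=B(x,r)$ we write
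\[
\sC(B)=\sC(x,r)=V(x,r)/\Psi(r).
\]

\begin{assumption}\label{ass}
There are a scale function $\Psi$ and constants $C_0,A\ge2$ and $r_0>0$ such that the following hold for every ball $B=B(x,r)$.
\begin{itemize}
\item[(A1)] $\mu(2B)\le C_0\mu(B)$.
\item[(A2)] $\int_B(f-f_B)^2\,d\mu\le C_0\Psi(r)\nu_f(AB)$ for all $f\in\cF$.
\item[(A3)] If $r<r_0$, there is a \emph{cutoff function} $\varphi\in\cF_{AB}$ with $0\le\varphi\le1$, $\varphi=1$ on $B$, and $\cE(\varphi,\varphi)\le C_0\,\sC(B)$.
\item[(A4)] (EHI) holds with the constants $C_0$ and $A$.
\end{itemize}
\end{assumption}

These conditions hold under volume doubling and two-sided sub-Gaussian heat kernel estimates \cite{BGK12,GHL15,KM23}. For small balls, $\sC(B)$ is comparable to the capacity of $B$ relative to $AB$.

\begin{theorem}\label{th:cap}
Suppose that Assumption~\ref{ass} holds and that $n$ is an integer with $2\le n\le\dm$. There is a constant $C_*$ with the following property. For every $\eps\in(0,1)$ and every sufficiently small $r$, there are $x\in K$ and a Borel probability measure $m$ on $K$ such that
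\begin{equation}\label{eq:cap}
\frac{\sC(y,s)}{\sC(x,r)}\le C_*\,m(B(y,s))^{1-2/n}\qquad\text{for all }y\in B(x,r)\text{ and }s\in[\eps r,r].
\end{equation}
\end{theorem}

It is essential that $C_*$ does not depend on $\eps$. For Brownian motion on $\R^n$, the two sides of \eqref{eq:cap} are comparable when $m$ is the normalized Lebesgue measure on $B(x,2r)$.

\begin{corollary}\label{cor:ds}
If Assumption~\ref{ass} holds and $\dm\ge2$, then
\[
\dm\le\liminf_{\eps\to0}\,\liminf_{r\to0}\,\sup_{y\in K}\frac{2\log\bigl(V(y,r)/V(y,\eps r)\bigr)}{\log\bigl(\Psi(r)/\Psi(\eps r)\bigr)}.
\]
\end{corollary}

With $\limsup_{r\to0}$ in place of $\liminf_{r\to0}$, this is the inequality of Chen and Murugan \cite{CM26}. They assume only (A1)--(A3). These conditions imply (A4) according to \cite{EB26}, a fact that we shall not use.

\begin{theorem}\label{th:example}
Let $n\ge2$ be an integer, $\beta>2$, and $\delta>0$. There are a compact geodesic space $(X,\sd)$, a doubling measure $\mu$ on $X$, and a strongly local regular Dirichlet form on $L^2(X,\mu)$ with the following properties.
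\begin{enumerate}
\item[(i)] The one-dimensional Hausdorff measure of $X$ is finite.
\item[(ii)] The martingale dimension is $n$.
\item[(iii)] The heat kernel is bounded above and below, for all $t>0$ and $x,y\in X$, by expressions of the form
\begin{equation}\label{eq:hke}
\frac{C}{V(x,t^{1/\beta})}\exp\Bigl(-C'\bigl(\sd(x,y)^\beta/t\bigr)^{1/(\beta-1)}\Bigr),\qquad C,C'>0.
\end{equation}
\item[(iv)] For $0<t\le1$, $\sup_xp_t(x,x)\lesssim t^{-(2+\delta)/2}$ and $\int_Xp_t(x,x)\,\mu(dx)\asymp t^{-1/\beta}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{th:main} requires no lower bound on the capacities of points. On the other hand, (EHI) is not among the hypotheses of \cite{Hi25}, so the criterion given there is not formally a special case of ours. When $\dCA\ge2$, Theorem~\ref{th:main} gives an upper bound and does not determine $\dm$.
\end{remark}

We rely on two known results on Harnack inequalities.

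\begin{theorem}\label{th:known}
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorems~2.10 and~4.5]{KM23}, building on \cite{BM18}.)} Suppose that $(K,\sd)$ has finite Assouad dimension and {\rm(EHI)} holds. Then Assumption~\ref{ass} holds with $\Psi(r)=r^\beta$ for some $\beta$, after a quasisymmetric change of metric and a time change by a smooth Radon measure of full quasi-support.
\item[(ii)] {\rm(\cite{GHL15}, \cite[Theorem~4.5]{KM23}; see \cite[Section~6]{Mu24b} for this form of \eqref{eq:CS}.)} Suppose that $\sd$ is geodesic and that {\rm(A1)} and {\rm(A2)} hold with $\Psi(r)=r^\beta$. Suppose also that each ball $B=B(x,r)$ admits $\varphi\in\cF\cap C_c(AB)$ with $0\le\varphi\le1$, $\varphi=1$ on $B$, and
\begin{equation}\label{eq:CS}
\int f^2\,d\nu_\varphi\le C_0\nu_f(AB)+C_0r^{-\beta}\int_{AB}f^2\,d\mu,\qquad f\in\cF.
\end{equation}
Then there is a continuous heat kernel with two-sided bounds of the form \eqref{eq:hke}.
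\end{enumerate}
\end{theorem}

In the rest of this section, Assumption~\ref{ass} is in force and all radii are small. By (A1), balls of comparable radii at a comparable distance have comparable values of $\sC$. Also, fixed dilates of balls of radius $r$ with $r$-separated centers have bounded overlap. We often use (A2) in the following form. If $E_0,E_1\subset B$, $f\le t_0$ on $E_0$, and $f\ge t_1>t_0$ on $E_1$, then
\begin{equation}\label{eq:two}
(t_1-t_0)^2\,\frac{\min\{\mu(E_0),\mu(E_1)\}}{\mu(B)}\,\sC(B)\le4C_0\,\nu_f(AB).
\end{equation}
In particular $K$ is connected, since the indicator of an open and closed set agrees on each ball with an element of $\cF$ having no energy there.

\begin{lemma}\label{lem:basic}
Let $B=B(x,r)$, and let $h\in\cF$ be bounded.
\begin{enumerate}
\item[(i)] $\int w^2\,d\mu\lesssim\Psi(r)\cE(w,w)$ for $w\in\cF_B$.
\item[(ii)] If $h$ is harmonic on $B$, it has a version continuous on $B$, and $\osc_{tB}h\lesssim t^{\alpha_0}\osc_Bh$ for $0<t\le1$. Here $\alpha_0>0$ depends only on $C_0$ and $A$.
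\item[(iii)] If $h$ is harmonic on $2AB$, then
\[
\sC(B)\bigl(\osc_Bh\bigr)^2\lesssim\nu_h(2AB)\quad\text{and}\quad\nu_h(B)\lesssim\sC(B)\bigl(\osc_{AB}h\bigr)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By connectedness, there is $y$ with $\sd(x,y)=2r$. The function $w$ vanishes on $B(y,r)\subset3B$, so the claim follows from (A2) on $3B$.

(ii) This is the usual iteration of (EHI).

(iii) We may assume $h_{2B}=0$. Choose $\alpha$ so that $V(y,tr)\gtrsim t^{2\alpha}\mu(B)$ for $y\in2B$ and $t\le1$. Put $\tau(y)=1-\sd(x,y)/(2r)$ and $N=\sup_{2B}\tau^\alpha|h|$, and take $y\in2B$ with $\tau(y)^\alpha|h(y)|\ge N/2$. On $B(y,\tau(y)r)$ we have $|h|\le2^{\alpha+1}|h(y)|$. By (ii), $|h|\ge|h(y)|/2$ on a concentric ball of comparable radius. Hence $N^2\mu(B)\lesssim\int_{2B}h^2\,d\mu$. Since $\sup_B|h|\le2^\alpha N$, the first inequality follows from (A2).

For the second, let $\varphi$ be a cutoff function for $B$. Testing harmonicity with $\varphi^2(h-h(x))$ gives $\int\varphi^2\,d\nu_h\le4\int(h-h(x))^2\,d\nu_\varphi$, and $\nu_\varphi$ is carried by $AB$.
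\end{proof}

\begin{lemma}\label{lem:pot}
Let $0<\delta<1/4$, $y\in B(x,R)$, $S=\{z\mid\sd(y,z)\le\delta R\}$, and $U=B(x,3A^2R)$. There is $e\in\cF_U$ with $0\le e\le1$ and $\cE(e,e)\lesssim\sC(x,R)$ such that
\begin{equation}\label{eq:var}
\cE(e,v)\ge0\quad\text{whenever $v\in\cF_U$ and $v\ge0$ q.e.\ on $S$},
\end{equation}
and $e\ge c_\delta$ q.e.\ on $B(x,R)$. The constant $c_\delta>0$ depends only on $\delta$ and the constants in Assumption~\ref{ass}.
\end{lemma}

\begin{proof}
Let $e$ minimize the energy among the elements of $\cF_U$ that are at least $1$ q.e.\ on $S$. It exists and is unique by Lemma~\ref{lem:basic}(i). It satisfies $0\le e\le1$ and \eqref{eq:var}, and it is harmonic on $U\setminus S$. The energy bound follows from (A3) for $B(x,3R)$.

Let $\varphi$ be a cutoff function for $B(x,3AR)$, let $0<\tau<1/2$, and put $g=\log\frac{1+\tau}{e+\tau}$. Taking $v=\varphi^2/(e+\tau)$ in \eqref{eq:var} gives
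\[
\nu_g(B(x,3AR))\le4\nu_\varphi(K)\lesssim\sC(x,R).
\]
Let $z\in B(x,2R)\setminus B(y,2\delta R)$. We have $g=0$ on $S$, and $g\ge\log(1/(2\tau))$ wherever $e\le\tau$. If $\tau$ is small in terms of $\delta$, then \eqref{eq:two} on $B(x,3R)$ shows that $e\le\tau$ cannot hold a.e.\ on $B(z,\delta R/A)$. Since $e$ is harmonic on $B(z,\delta R)$, (EHI) gives $e\ge c_\delta:=\tau/C_0$ on $B(z,\delta R/A)$. Thus $e\ge c_\delta$ q.e.\ on $B(x,2R)\setminus B(y,2\delta R)$.

Finally, take $\chi\in\cF\cap C_c(B(y,4\delta R))$ with $0\le\chi\le1$ and $\chi=1$ on $B(y,3\delta R)$. The function $w=\chi(c_\delta-e)^+$ vanishes q.e.\ outside $B(y,2\delta R)$, so $0\le\cE(e,w)=-\cE(w,w)$. By Lemma~\ref{lem:basic}(i), $w=0$.
\end{proof}

\section{Proof of the upper bounds}\label{sec:proof}
For $\bff=(f_1,\dots,f_n)\in\cF^n$, put
\[
\nu_\bff=\frac1n\sum_{i=1}^n\nu_{f_i},\qquad\sD_\bff=\sum_{i,j=1}^n\bigl|\nu_{f_i,f_j}-\delta_{ij}\nu_\bff\bigr|.
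\]
The measure $\sD_\bff$ records how far the energy matrix is from being scalar. For smooth $\psi$, the chain rule gives $\nu_{\psi(\bff)}\le n|\nabla\psi(\bff)|^2\nu_\bff$.

The next proposition is the core of the argument. It provides coordinates in which the energy measure looks like a measure of bounded density, down to an arbitrarily small scale.

\begin{proposition}\label{prop:key}
Suppose that Assumption~\ref{ass} holds and $2\le n\le\dm$. For every sufficiently small $\eta>0$ and every $r$ that is small enough in terms of $\eta$, there are a ball $B=B(x,r)$ and a bounded $\bh\in\cF^n$ such that the following hold with $B'=A(A+1)B$.
\begin{enumerate}
\item[(a)] $\nu_\bh(B)=\sC(B)$ and $\nu_\bh(B')\lesssim\sC(B)$.
\item[(b)] $\nu_\bh\bigl(B'\cap\{|\bh-a|<\rho\}\bigr)\lesssim\sC(B)\rho^n$ for all $a\in\R^n$ and $\rho\ge\eta^{1/n}$.
\item[(c)] $\mu\bigl(2B\cap\{|\bh-a|<\eta^{1/n}\}\bigr)\lesssim\mu(B)/\log(1/\eta)$ for all $a\in\R^n$.
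\end{enumerate}
The implicit constants do not depend on $\eta$ or $r$.
\end{proposition}

\begin{proof}
Put $R=A(A+1)r$ and $\Lambda=8A^4(A+1)$. The proof has five steps.

\smallskip
\textbf{Step 1 (Choice of the functions).}
The bounded functions in the domain of $L$ are dense in $\cF$. By Theorem~\ref{th:index}, there is an $n$-tuple $\bff$ of them for which $Z=(d\nu_{f_i,f_j}/d\nu)$ is positive definite on a set of positive $\nu$-measure. Choose a positive definite matrix $Z_0$ in the essential range of $Z$, and replace $\bff$ by $Z_0^{-1/2}\bff$. The identity matrix now lies in the essential range. By inner regularity, there is a compact set $F$ with
\[
\nu_\bff(F)>0\quad\text{and}\quad\sD_\bff(F)\le\eta\,\nu_\bff(F).
\]

\textbf{Step 2 (Choice of the ball).}
We use an averaging argument like the selection of windows in \cite{Hi25}. If $r$ is small, the $\Lambda r$-neighborhood $O$ of $F$ satisfies
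\[
\lambda(O)\le5\nu_\bff(F),\qquad\text{where }\lambda=\nu_\bff+\eta^{-1}\sD_\bff+\eta^{-2}\Psi(r)|L\bff|^2\mu .
\]
Let $B_k$ be the balls of radius $r$ centered at a maximal $r$-separated subset of $F$. They cover $F$, and the balls $\Lambda B_k\subset O$ have overlap at most $J\lesssim1$. Hence $\sum_k\lambda(\Lambda B_k)\le5J\sum_k\nu_\bff(B_k)$. Therefore one of them, $B=B(x,r)$, satisfies
\begin{equation}\label{eq:select}
\nu_\bff(B)>0\quad\text{and}\quad\lambda(\Lambda B)\le5J\nu_\bff(B).
\end{equation}

Let $w_i$ be the $\cE$-orthogonal projection of $f_i$ onto $\cF_{\Lambda B}$, and put $h_i=f_i-w_i$. Then $h_i$ is harmonic on $\Lambda B$, and it is bounded by the Markov property. Since $\cE(w_i,w_i)=-\int w_iLf_i\,d\mu$, Lemma~\ref{lem:basic}(i) and \eqref{eq:select} give
\[
\cE(w_i,w_i)\lesssim\Psi(r)\int_{\Lambda B}(Lf_i)^2\,d\mu\lesssim\eta^2\nu_\bff(B).
\]
By the Cauchy--Schwarz inequality, $|\nu_{h_i,h_j}-\nu_{f_i,f_j}|(\Lambda B)\lesssim\eta\,\nu_\bff(B)$. For small $\eta$ we can therefore multiply $\bh=(h_1,\dots,h_n)$ by a constant so that
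\begin{equation}\label{eq:norm}
\nu_\bh(B)=\sC(B),\qquad\nu_\bh(\Lambda B)\lesssim\sC(B),\qquad\sD_\bh(\Lambda B)\lesssim\eta\,\sC(B).
\end{equation}
This proves (a).

\smallskip
\textbf{Step 3 (Non-degeneracy of the coordinates).}
By \eqref{eq:norm} and Lemma~\ref{lem:basic}(iii), the image of $B(x,4A^2R)$ under $\bh$ has diameter at most $C_1\lesssim1$. By the same lemma, there are $y_\pm\in AB$ with $|\bh(y_+)-\bh(y_-)|\ge4c_0$, where $1\lesssim c_0\le1$. Lemma~\ref{lem:basic}(ii) provides $\delta$ with $1\lesssim\delta\le r/R$ such that $|\bh-\bh(y_\pm)|\le c_0$ on the closed ball of radius $\delta R$ about $y_\pm$. Thus, for each $a\in\R^n$, one of these two balls, denoted by $S_a$, satisfies
\begin{equation}\label{eq:Sa}
S_a\subset(A+1)B,\qquad\mu(S_a)\gtrsim\mu(B),\qquad|\bh-a|\ge c_0\ \text{ on }S_a.
\end{equation}

\textbf{Step 4 (The image of the energy measure).}
For $\rho\ge c_0/4$, (b) follows from (a). Let $\rho<c_0/4$. We may assume that the set in (b) is non-empty, so that $|\bh-a|\le C_1+\rho$ on $U=B(x,3A^2R)$.

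Fix a smooth function $\chi\ge0$ on $\R^n$ that equals $1$ on $\{|z|\le1\}$ and vanishes on $\{|z|\ge2\}$. Let $G$ be the Newtonian kernel if $n\ge3$, and let $G(z)=(2\pi)^{-1}\log((C_1+1)/|z|)$ if $n=2$. Define
\[
\phi=G*\chi((\cdot-a)/\r ho),\qquad u=\phi(\bh).
\]
Then $-\Delta\phi=\chi((\cdot-a)/\rho)$. By scaling, the second derivatives of $\phi$ are bounded independently of $\rho$. Moreover, $u\ge0$ on $U$, and $u\lesssim\rho^n$ on $S_a$ by \eqref{eq:Sa}.

Let $e$ be the function of Lemma~\ref{lem:pot} for $S=S_a$. We test the harmonicity of $h_i$ with $e^2\partial_i\phi(\bh)\in\cF_U$ and sum over $i$. This gives
\[
\nu_{u,e^2}(K)=-\sum_{i,j}\int e^2\,\partial_{ij}\phi(\bh)\,d\nu_{h_i,h_j}\ge\int e^2\chi\Bigl(\frac{\bh-a}{\rho}\Bigr)d\nu_\bh-C\,\sD_\bh(U).
\]
On the other hand, the Leibniz rule and \eqref{eq:var} with $v=e\,(\sup_{S_a}u-u)$ give
\[
\nu_{u,e^2}(K)=4\cE(eu,e)-2\int u\,d\nu_e\le4\cE(e,e)\sup_{S_a}u\lesssim\sC(B)\rho^n.
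\]
Since $e\gtrsim1$ q.e.\ on $B'=B(x,R)$, these two inequalities and \eqref{eq:norm} show that
\[
\nu_\bh\bigl(B'\cap\{|\bh-a|<\rho\}\bigr)\lesssim\sC(B)(\rho^n+\eta).
\]
This proves (b).

\smallskip
\textbf{Step 5 (The image of the reference measure).}
Put $\rho_1=\eta^{1/n}$ and $N=\log(c_0/\rho_1)$, so that $N\asymp\log(1/\eta)$ for small $\eta$. Take a smooth function $\psi$ that equals $1$ for $|z-a|\le\rho_1$, vanishes for $|z-a|\ge c_0$, and satisfies $|\nabla\psi(z)|\le2/(N|z-a|)$. We apply (b) on the $O(N)$ dyadic annuli $\{t\le|z-a|<2t\}$ with $t=2^k\rho_1\le c_0$. As $n\ge2$,
\[
\nu_{\psi(\bh)}(B')\lesssim\frac{\sC(B)}{N^2}\sum_tt^{n-2}\lesssim\frac{\sC(B)}N.
\]
The function $\psi(\bh)$ vanishes on $S_a$ and equals $1$ on the set $E_1$ appearing in (c). By \eqref{eq:two} on $(A+1)B$,
\[
\min\{\mu(S_a),\mu(E_1)\}\lesssim\mu(B)/N.
\]
For small $\eta$, \eqref{eq:Sa} shows that the minimum is $\mu(E_1)$. This proves (c).
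\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cap}]
Apply Proposition~\ref{prop:key}, and let $m$ be the normalized restriction of $\nu_\bh$ to $2B$. Fix $y\in B$ and $s\in[\eps r,r]$. Put $B''=B(y,s/A)$, and let $P$ be the image under $\bh$ of the normalized restriction of $\mu$ to $B''$.

By (A1), $\mu(B'')/\mu(B)$ is bounded below in terms of $\eps$. By (c), we can choose $\eta$, depending on $\eps$ but not on $y$ or $s$, so that every open ball of radius $\eta^{1/n}$ in $\R^n$ has $P$-measure less than $1/2$. Let $\rho$ be the largest number of the form $2^k\eta^{1/n}$, $k\ge0$, such that every open ball of radius $\rho$ has $P$-measure less than $1/2$.

Some ball of radius $2\rho$ has $P$-measure at least $1/2$. Covering it by balls of radius $\rho/2$, we find $a\in\R^n$ with
\[
P(|z-a|<\rho/2)\gtrsim1\quad\text{and}\quad P(|z-a|\ge\rho)>1/2.
\]
Take a smooth $\psi$ that equals $1$ on the first set, vanishes on the second, and satisfies $|\nabla\psi|\le4/\rho$. We apply \eqref{eq:two} to $\psi(\bh)$ on $B''$, and then use (a) and (b):
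\begin{align*}
\sC(y,s)&\lesssim\rho^{-2}\nu_\bh\bigl(B(y,s)\cap\{|\bh-a|<\rho\}\bigr)\\
&\lesssim\sC(B)\,\rho^{-2}\min\{m(B(y,s)),\rho^n\}\le\sC(B)\,m(B(y,s))^{1-2/n}.
\end{align*}
None of the implicit constants depends on $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ds}]
Let $2\le n\le\dm$, and take $x$ and $m$ from Theorem~\ref{th:cap}. Cover $B(x,r)$ by boundedly overlapping balls of radius $\eps r$ centered in it. One of them, $B(y,\eps r)$, satisfies $m(B(y,\eps r))\lesssim v$, where $v=V(y,\eps r)/V(y,r)$. Then \eqref{eq:cap} yields $v^{2/n}\lesssim\Psi(\eps r)/\Psi(r)$. Take logarithms, and let $r\to0$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may suppose $\dCA(K,\sd)<\infty$. Both sides of the desired inequality are unchanged by the operations in Theorem~\ref{th:known}(i), so we may also suppose that Assumption~\ref{ass} holds. Since $K$ is connected, $\dCA(K,\sd)\ge1$.

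It remains to rule out the following situation: $2\le n\le\dm$, and some metric $\theta$ that is quasisymmetric to $\sd$, with distortion function $\omega$, has Assouad dimension less than a number $q<n$. In this proof, constants may depend on $\theta$ and $q$, but not on $\eps$. All balls are taken in the metric $\sd$.

Let $\eps$ be small, and take $B=B(x,r)$ and $m$ from Theorem~\ref{th:cap}. Choose $z$ with $\sd(x,z)=r/(2A)$, and rescale $\theta$ so that $\theta(x,z)=1$. Let $\{x_i\}$ be a maximal $\eps r$-separated subset of $B$, and put
\[
B_i=B(x_i,\eps r),\qquad t_i=\sup\{\theta(x_i,y)\mid y\in2AB_i\}.
\]

Quasisymmetry gives $\theta(x,x_i)\le\omega(2A)$ for all $i$, and $\theta(x_i,x_j)\ge t_i/\omega(2A)$ for $j\ne i$. One of $x$ and $z$ is at $\sd$-distance at least $r/(4A)$ from $x_i$, so also $t_i\lesssim\omega(8A^2\eps)$. By the Assouad bound, the number of indices with $2^{-k-1}<t_i\le2^{-k}$ is $O(2^{kq})$. Consequently,
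\begin{equation}\label{eq:small}
\sum_it_i^n\lesssim\omega(8A^2\eps)^{n-q}.
\end{equation}

Let $\varphi_i$ be a cutoff function for $B_i$, and put $u=\theta(x,\cdot)$. Since $\sum_i\varphi_i\ge1$ on $B$, there is $g\in\cF$ with
\[
g=\frac{\sum_iu(x_i)\varphi_i}{\sum_i\varphi_i}\quad\text{on }B.
\]
On $B\cap AB_i$ we have $|g-u(x_i)|\le t_i$. The partial derivative of $g$ with respect to $\varphi_i$ is $(u(x_i)-g)/\sum_j\varphi_j$. The chain rule and bounded overlap therefore give
\[
\nu_g(B)\lesssim\sum_it_i^2\,\sC(B_i).
\]

Choose $\delta_1\le1/(2A)$ with $\omega(2A\delta_1)\le1/4$. Then $u\le1/4$ on $B(x,\delta_1r)$ and $u\ge3/4$ on $B(z,\delta_1r)$. Also $|g-u|\le2\max_it_i\le1/8$ on $B$ when $\eps$ is small. Applying \eqref{eq:two} on $A^{-1}B$, then \eqref{eq:cap} and H\"older's inequality, we obtain
\[
1\lesssim\sum_it_i^2\frac{\sC(B_i)}{\sC(B)}\lesssim\Bigl(\sum_it_i^n\Bigr)^{2/n}\Bigl(\sum_im(B_i)\Bigr)^{1-2/n}\lesssim\Bigl(\sum_it_i^n\Bigr)^{2/n}.
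\]
This contradicts \eqref{eq:small} as $\eps\to0$.
\end{proof}

\section{Examples}
\subsection{Consequences of the conformal bound}\label{sec:appl}
Here $(\cE,\cF)$ is any non-zero form as in Section~\ref{sec:def} that satisfies (EHI). No symmetry or self-similarity of the form is assumed, and $\mu$ is arbitrary.

\begin{enumerate}
\item If $\dCA(K,\sd)<2$, then $\dm=1$. This covers every space that is quasisymmetric to a porous subset of the plane, because porous subsets of $\R^N$ have Assouad dimension less than $N$ \cite{MT10}. In particular, it covers all planar Sierpinski carpets and gaskets. For porous subsets of $\R^N$ we get $\dm\le N-1$.
\item If $K$ is quasisymmetric to $\R^N$, then $\dm\le N$, however singular the diffusion is. By \cite{Mu24a}, the same bound holds for the analytic dimension of such a space when it carries Gaussian heat kernel estimates. For $N=2$, this last statement follows from David and Kleiner \cite{DK19}.
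\item Murugan's inequality $\dm\le\dim_{\mathrm H}K$ is valid whenever the Hausdorff and Assouad dimensions of $K$ agree. This includes every Ahlfors regular space, even if the reference measure of the diffusion is not Ahlfors regular.
\end{enumerate}

\subsection{A space of finite length with martingale dimension $n$}\label{sec:curve}
We prove Theorem~\ref{th:example}. The space will be the union of a graph and a Cantor set $E\subset[0,1]^n$ of positive Lebesgue measure. The set $E$ carries the Euclidean energy, but it is very small in the metric $\sd$.

Fix $\gamma>n$ with $2(n-2)/(\beta\gamma)\le\delta$. Distances in $[0,1]^n$ are taken in the maximum norm. In this subsection, implicit constants may depend on all the parameters of the construction, including $E$.

\medskip
\textbf{Step 1 (Weights on cubes).}
Let $M$ be a large multiple of $4$. A \emph{cube} of level $j$ is a closed $M$-adic subcube $Q$ of $[0,1]^n$ with side $\ell(Q)=M^{-j}$. We write $Q^*$ for the union of the cubes of the same level that meet $Q$.

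A child of $Q$ is \emph{outer} if it meets $\partial Q$. It is \emph{central} if it lies in the concentric cube of half the side. Otherwise it is \emph{intermediate}. Set $\sr([0,1]^n)=1$, and for a child $Q'$ of $Q$ set
\[
\frac{\sr(Q')}{\sr(Q)}=\begin{cases}M^{-1}&\text{if $Q'$ is outer},\\ b&\text{if $Q'$ is intermediate},\\ M^{-2^{n+1}\gamma}&\text{if $Q'$ is central}.\end{cases}
\]
We choose $b$ so that
\begin{equation}\label{eq:mass}
\sm(Q):=\ell(Q)^{n-2}\,\sr(Q)^\beta
\end{equation}
is the sum of the values of $\sm$ on the children of $Q$. The outer and central children account for a proportion at most $2nM^{1-\beta}+M^{2-\beta}$ of $\sm(Q)$. The number of intermediate children is between $M^n/2$ and $M^n$. So for large $M$ such a $b$ exists and satisfies $1/2\le M^2b^\beta\le2$. Because $\beta>2$, we can fix $M\ge8$ with
\begin{equation}\label{eq:b}
5/M\le b<1.
\end{equation}

If two cubes of the same level meet, then all their ancestors after the first distinct pair are outer children. Hence their weights $\sr$ are comparable.

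\medskip
\textbf{Step 2 (The set $E$ and its Whitney cubes).}
For almost every point, the proportion of central cubes among those containing it tends to $2^{-n}$, by the law of large numbers. By Egorov's theorem, there is a compact set $E$ with $\mathcal L^n(E)>0$ on which this convergence is uniform. We may take $E$ disjoint from the boundaries of all cubes.

Let $\cT$ be the family of cubes $Q$ with $Q^*\cap E\ne\emptyset$. It is closed under taking parents. Let $\cW$ consist of the children of members of $\cT$ that are not in $\cT$; we call them \emph{leaves}. They tile $[0,1]^n\setminus E$ in a locally finite way.

If $Q\in\cT$, then all the cubes forming $Q^*$ belong to $\cT\cup\cW$. It follows that touching leaves differ by at most one level, and so they have comparable values of $\ell$, $\sr$ and $\sm$. By the choice of $E$ and of the central weight,
\begin{equation}\label{eq:tiny}
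\sr(Q)\lesssim\ell(Q)^\gamma,\qquad Q\in\cT\cup\cW.
\end{equation}

A \emph{chain} is a finite sequence of leaves in which consecutive members touch.

\begin{lemma}\label{lem:chain}
Let $Q\in\cT$.
\begin{enumerate}
\item[(i)] Any two leaves in $Q^*$ are joined by a chain $(W_i)$ in $Q^*$ with $\sum_i\sr(W_i)\lesssim\sr(Q)$ and $\sum_i\ell(W_i)\lesssim\ell(Q)$.
\item[(ii)] If $W_0,\dots,W_k$ is a chain with $W_0\subset Q$ and $W_k\not\subset Q^*$, then $\sum_{0<i<k}\sr(W_i)\gtrsim\sr(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An edge of a cube $P\in\cT\cup\cW$ is disjoint from $E$. It is therefore a finite union of edges of leaves $W\subset P$. These leaves touch $\partial P$, so $\sr(W)/\ell(W)=\sr(P)/\ell(P)$. They form a chain of total weight $\sr(P)$ and total side $\ell(P)$.

For $P\in\cT$, we can thus pass from a corner of any child of $P$ to a corner of $P$, along edges of children, at costs $O(\sr(P))$ and $O(\ell(P))$. We do this along the ancestors of each of the two given leaves, up to the level of $Q$. The costs decrease geometrically because $b<1$. Finally, each cube in $Q^*$ shares a corner with $Q$.

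(ii) On $[-1,1]^n$, put $\Phi(z)=g(\|z\|_\infty)z$. Here $g=0$ on $[0,1/2]$, $g=1$ on $[3/4,1]$, and $g$ is affine in between. This map is $5$-Lipschitz. It is the identity on the outer children and constant on the central ones.

Let $\Phi_l$ act as a rescaled copy of $\Phi$ in each cube of level $l$. It is continuous and maps each such cube $P$ into itself. By \eqref{eq:b}, its Lipschitz constant on a child $P'$ of $P$ is at most $M\sr(P')/\sr(P)$.

Let $j$ be the level of $Q$, and put $\Pi=\Phi_j\circ\Phi_{j+1}\circ\dots\circ\Phi_J$, where $J$ exceeds all levels occurring in the chain. For a leaf $W$ of the chain that lies in a cube $P\subset Q^*$ of level $j$, multiplying the Lipschitz constants gives
\[
\diam\Pi(W)\le\ell(P)\,\sr(W)/\sr(P)\lesssim\ell(Q)\,\sr(W)/\sr(Q).
\]
We may assume that $W_k$ is the first leaf not contained in $Q^*$. The map $\Pi$ preserves all cubes of level $j$. Hence the connected set $\bigcup_{i<k}\Pi(W_i)$ meets both $Q$ and a cube of level $j$ disjoint from $Q$, and its diameter is at least $\ell(Q)$. Thus $\sum_{i<k}\sr(W_i)\gtrsim\sr(Q)$. Since $k\ge2$ and $\sr(W_0)\asymp\sr(W_1)$, the claim follows.
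\end{proof}

\textbf{Step 3 (The metric space).}
For each ordered pair $(W,W')$ of distinct touching leaves, take a copy of $[0,1]$, called an \emph{arm} of $W$. Give it the length element $\sr(W)\,dt$. Identify the points $0$ of all the arms of $W$ to a single vertex $v_W$. Identify the point $1$ of the arm $(W,W')$ with the point $1$ of the arm $(W',W)$.

Let $S_W$ be the union of the arms of $W$, and let $S_W^+$ be the union of the $S_{W'}$ over all leaves $W'$ meeting $W$. Let $(X,\sd)$ be the completion of the resulting metric graph $\Gamma$.

By Lemma~\ref{lem:chain}(i), the nested cubes containing a point of $E$ determine a point of $X$. By (ii), distinct points of $E$ determine distinct points of $X\setminus\Gamma$. Any sequence of distinct leaves has a subsequence converging to a point of $E$, and that point is interior to every cube containing it. It follows that $X=\Gamma\sqcup E$ is compact and that $E$ keeps its topology. As a compact length space, $X$ is geodesic.

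For a union $P$ of cubes from $\cT\cup\cW$, put
\[
X_P=(E\cap P)\cup\bigcup_{W\subset P}S_W,\qquad X_P^+=(E\cap P)\cup\bigcup_{W\subset P}S_W^+.
\]
Lemma~\ref{lem:chain} gives
\begin{equation}\label{eq:cells}
\diam X_{Q^*}^+\lesssim\sr(Q),\qquad\dist(X_Q,X\setminus X_{Q^*})\gtrsim\sr(Q)\qquad(Q\in\cT).
\end{equation}
There are $M^{nj}$ cubes of level $j$, and $\gamma>n$. So \eqref{eq:tiny} implies $\sum_{Q\in\cT\cup\cW}\sr(Q)<\infty$. Hence $\Gamma$ has finite length and $E$ has length zero. This proves Theorem~\ref{th:example}(i).

\medskip
\textbf{Step 4 (The measure and the Dirichlet form).}
We first give the interval walk dimension $\beta$. Choose $p\in(0,1/3)$ with $2/p+1/(1-2p)=3^\beta$, which is possible as $3^\beta>9$. Put $q=3^{-\beta}/p$. Then $pq=(1-2p)(1-2q)=3^{-\beta}$.

Let $\sP$ and $\sS$ be the ternary self-similar probability measures on $[0,1]$ with weights $(p,1-2p,p)$ and $(q,1-2q,q)$. Both are doubling, since their first and last weights agree. Therefore
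\begin{equation}\label{eq:ps}
\sP(I)\,\sS(I)\asymp|I|^\beta\quad\text{for all intervals }I\subset[0,1].
\end{equation}
We regard $\sP$ and $\sS$ as measures on every arm.

Define $\mu$ by $\mu(E)=0$ and by letting $\mu|_{S_W}$ be the multiple of $\sP$ with total mass $\sm(W)$. By \eqref{eq:tiny}, the total $\sm$-mass of the level $j$ cubes in $\cT$ tends to zero. Hence $\mu(X_Q)=\sm(Q)$ for all $Q\in\cT\cup\cW$.

Let $\cC$ be the algebra of all $f\in C(X)$ such that $df=f'\,d\sS$ on each arm, with $|f'|\le C_f\,\ell(W)$ on $S_W$ for some constant $C_f$. Take a Lipschitz Whitney partition of unity $\{\chi_W\}$ on $[0,1]^n\setminus E$, with $\chi_W$ supported within distance $\ell(W)/(2M)$ of $W$. For $f\in\cC$, define $\tilde f=f$ on $E$ and $\tilde f=\sum_Wf(v_W)\chi_W$ off $E$. On each leaf $W$,
\begin{equation}\label{eq:whit}
|\tilde f-f(v_W)|+\ell(W)|\nabla\tilde f|\lesssim\osc_{S_W^+}f.
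\end{equation}
By Lemma~\ref{lem:chain}(i), the oscillation of $f$ on $X_{Q^*}^+$ is $O(C_f\ell(Q))$ for $Q\in\cT$. Together with \eqref{eq:whit}, this shows that $\tilde f$ is Lipschitz on $[0,1]^n$.

Conversely, a Lipschitz function $\phi$ on $[0,1]^n$ has a \emph{lift} in $\cC$. The lift equals $\phi$ on $E$, takes at $v_W$ the value of $\phi$ at the center of $W$, and is affine in $\sS$ between neighboring vertices. Lifts and functions supported in $\Gamma$ separate points, so $\cC$ is dense in $C(X)$.

For $f\in\cC$, put
\begin{equation}\label{eq:energy}
\nu_f=|\nabla\tilde f|^2\,\mathcal L^n|_E+\sum_{W\in\cW}\ell(W)^{n-2}(f')^2\,\sS|_{S_W},\qquad\cE(f,f)=\tfrac12\nu_f(X).
\end{equation}
Almost everywhere on $E$, the gradient $\nabla\tilde f$ is determined by $f|_E$ and obeys the chain rule. Thus $\cE$ is Markovian and strongly local. The Cauchy--Schwarz inequality and \eqref{eq:whit} give
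\begin{equation}\label{eq:ext}
\ell(W)^{n-2}\bigl(\osc_{S_W^+}f\bigr)^2\lesssim\nu_f(S_W^+),\qquad\int_{Q^*}|\nabla\tilde f|^2\,dz\lesssim\nu_f(X_{Q^*}^+)\quad(Q\in\cT).
\end{equation}

To see that $\cE$ is closable on $L^2(X,\mu)$, let $(f_k)$ be $\cE$-Cauchy with $f_k\to0$ in $L^2(X,\mu)$. On each arm, $f_k\to0$ uniformly and $f_k'\to0$ in $L^2(\sS)$. By \eqref{eq:ext}, $\tilde f_k$ converges in $W^{1,2}((0,1)^n)$ to a function $g$ that vanishes off $E$. On almost every line parallel to a coordinate axis, $g$ is continuous and $E$ is nowhere dense. Hence $g=0$, and so $\cE(f_k,f_k)\to0$.

The closure $(\cE,\cF)$ is a strongly local regular Dirichlet form \cite[Section~3.1]{FOT11}, and its energy measures on $\cC$ are given by \eqref{eq:energy}. Energy matrices have rank at most one on $\Gamma$ and at most $n$ on $E$. The lifts of the coordinate functions have rank $n$ almost everywhere on $E$. By Theorem~\ref{th:index}, $\dm=n$. This proves Theorem~\ref{th:example}(ii).

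\medskip
\textbf{Step 5 (Doubling and the functional inequalities).}
We verify the hypotheses of Theorem~\ref{th:known}(ii). By density and Fatou's lemma, it suffices to consider $f\in\cC$. Let $B=B(x,R)$ with $R\le\diam X$. Put $\sr(x)=\sr(W)$ if $x\in S_W$ (choosing one $W$ if there are two), and $\sr(x)=0$ if $x\in E$. Fix $c_1>0$ so small that, whenever $R\le c_1\sr(x)$, the ball $2B$ lies in $S_W^+$ and contains at most one endpoint of an arm.

\smallskip
\emph{Case 1: $R\le c_1\sr(x)$.}
Let $I\subset[0,1]$ be an interval of length $R/\sr(W)$ containing the coordinate of $x$. The ball $2B$ consists of boundedly many intervals, all with coordinates within $O(|I|)$ of $I$. By doubling, \eqref{eq:mass} and \eqref{eq:ps},
\begin{equation}\label{eq:vol1}
\mu(B)\asymp\mu(2B)\asymp\sm(W)\sP(I)\asymp R^\beta\,\ell(W)^{n-2}/\sS(I).
\end{equation}
Since $2B$ is connected and $\sS(2B)\lesssim\sS(I)$, we get
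\[
R^{-\beta}\mu(B)\bigl(\osc_{2B}f\bigr)^2\lesssim\nu_f(2B).
\]
This gives (A2).

Every path from $B$ to the complement of $\frac32B$ has $\sS$-length $\gtrsim\sS(I)$. A truncated linear function of the $\sS$-distance to $B$ therefore gives $\varphi$ with $\varphi=1$ on $B$, support in $2B$, and $\nu_\varphi(X)\lesssim R^{-\beta}\mu(B)$. Now \eqref{eq:CS} follows from the last display and the bound $\sup_{2B}f^2\le2(f^2)_{2B}+2(\osc_{2B}f)^2$.

\smallskip
\emph{Case 2: $R>c_1\sr(x)$.}
By \eqref{eq:cells}, there is $Q\in\cT$ with $x\in X_Q$, $\sr(Q)\asymp R$, and $B\subset X_{Q^*}$. Moreover, $X_{Q^*}^+$ lies in a bounded dilate of $B$. The ball $B$ contains either $X_{Q'}$ or a definite portion of an arm of $Q'$, for some cube $Q'$ a bounded number of generations below $Q$. Hence
\begin{equation}\label{eq:vol2}
\mu(B)\asymp\sm(Q)\asymp R^\beta\ell(Q)^{n-2}.
\end{equation}
Estimates \eqref{eq:vol1} and \eqref{eq:vol2} agree when $R\asymp\sr(x)$, and together they give (A1).

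Write $\langle f\rangle_P$ for the Lebesgue mean of $\tilde f$ over $P$. We claim that, for all $Q\in\cT$,
\begin{equation}\label{eq:PI}
\int_{X_{Q^*}}\bigl(f-\langle f\rangle_{Q^*}\bigr)^2\,d\mu\lesssim\sr(Q)^\beta\,\nu_f(X_{Q^*}^+).
\end{equation}
This implies (A2).

Let $j$ be the level of $Q$. For a leaf $W\subset Q^*$, define $g_k$ on $S_W$ to be $\langle f\rangle_P$. Here $P$ is the ancestor of $W$ of level $j+k$, or $P=W$ if $W$ has level at most $j+k$. The Euclidean Poincar\'e inequality and \eqref{eq:mass} give
\[
\int_{X_{Q^*}}(g_{k+1}-g_k)^2\,d\mu\lesssim\sum_P\frac{\sm(P)}{\ell(P)^{n-2}}\int_P|\nabla\tilde f|^2\,dz\lesssim b^{k\beta}\,\sr(Q)^\beta\int_{Q^*}|\nabla\tilde f|^2\,dz,
\]
where $P$ runs over the cubes of $\cT$ of level $j+k$ in $Q^*$. The difference $g_0-\langle f\rangle_{Q^*}$ obeys the same bound with $k=0$. The $L^2$-norms of these differences are summable, and $g_k\to\langle f\rangle_W$ on $S_W$. Finally, by \eqref{eq:whit} and \eqref{eq:ext},
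\[
\int_{S_W}(f-\langle f\rangle_W)^2\,d\mu\lesssim\sr(W)^\beta\nu_f(S_W^+).
\]
Summing over $W$ and using \eqref{eq:ext} again proves \eqref{eq:PI}.

It remains to prove \eqref{eq:CS}. If $Q$ has level $0$ or $1$, then $R\asymp1$ and we take $\varphi=1$. Otherwise let $P$ be the grandparent of $Q$, and let $\varphi$ be the lift of
\[
z\mapsto\min\bigl\{1,\bigl(2-4\dist(z,P)/\ell(P)\bigr)^+\bigr\}.
\]
Then $\varphi=1$ on $X_{Q^*}$, and $\varphi=0$ outside $X_{P^*}^+$, which lies in a bounded dilate of $B$. Also $\nu_\varphi|_E\lesssim\ell(P)^{-2}\mathcal L^n|_E$ and $\nu_\varphi(S_W)\lesssim\ell(P)^{-2}\ell(W)^n$.

Put $a=\langle f\rangle_{P^*}$. By \eqref{eq:whit}, \eqref{eq:ext} and the Euclidean Poincar\'e inequality,
\[
\int(f-a)^2\,d\nu_\varphi\lesssim\ell(P)^{-2}\Bigl(\int_{P^*}(\tilde f-a)^2\,dz+\sum_{W\subset P^*}\ell(W)^n\bigl(\osc_{S_W^+}f\bigr)^2\Bigr)\lesssim\nu_f(X_{P^*}^+).
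\]
By \eqref{eq:mass} and \eqref{eq:PI} for $P$,
\[
a^2\nu_\varphi(X)\lesssim a^2\,\frac{\sm(P)}{\sr(P)^\beta}\lesssim R^{-\beta}\int_{X_{P^*}}f^2\,d\mu+\nu_f(X_{P^*}^+).
\]
These two estimates give \eqref{eq:CS}. Theorem~\ref{th:known}(ii) now yields Theorem~\ref{th:example}(iii).

\medskip
\textbf{Step 6 (The spectral dimensions).}
By \eqref{eq:tiny}, \eqref{eq:vol1} and \eqref{eq:vol2}, we have $V(x,R)\gtrsim R^{\beta+(n-2)/\gamma}$ for all $x$ and all $R\le1$. The choice of $\gamma$ then gives $p_t(x,x)\lesssim t^{-(2+\delta)/2}$ for $t\le1$.

By \eqref{eq:hke} and doubling, $\int p_t(x,x)\,\mu(dx)$ is comparable to the cardinality of a maximal $t^{1/\beta}$-separated subset of $X$. Since $X$ is connected and has finite length, this cardinality is comparable to $t^{-1/\beta}$. This proves (iv) and completes the proof of Theorem~\ref{th:example}.\qed

\begin{remark}
The space $X$ has Hausdorff, packing and Minkowski dimension one. By Theorem~\ref{th:main}, its conformal Assouad dimension is at least $n$. The construction needs $\beta>2$ for \eqref{eq:b}, which prevents the contracted central cubes from creating shortcuts. For $\beta=2$ no such example exists, by \cite{Mu24a}.
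\end{remark}

\end{document}
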